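\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}

\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}

\title{Equivariant additive selections and the Steiner point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Steiner point is the only way to choose a point in every convex body of $\R^n$, $n\geq 2$, that is compatible with Minkowski addition and with rotations. The classical characterizations of Shephard and Schneider assume continuity; we assume neither continuity nor measurability. For $n \geq 3$ the proof combines the spectral gap of the rotation group with Alberti's rank one theorem. We also show that the compact convex sets of an infinite-dimensional Hilbert space admit no such choice at all, which strengthens a theorem of Vitale.
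\end{abstract}

\maketitle

\section{Introduction}

Let $\K^n$ be the set of convex bodies, i.e. non-empty compact convex sets, in $\R^n$, and let $h_K$ be the support function of $K \in \K^n$. A map $s:\K^n \to \R^n$ is called {\it additive} if
\begin{displaymath}
 s(K+L)=s(K)+s(L), \quad K,L \in \K^n,
\end{displaymath}
{\it equivariant} if $s(\gamma K)=\gamma s(K)$ for all $\gamma \in \SO(n)$, and a {\it selection} if $s(K) \in K$ for all $K$. An additive selection automatically commutes with translations.

The basic example with all three properties is the Steiner point
\begin{displaymath}
 \st(K):=n\int_{S^{n-1}} h_K(u)\,u\, d\sigma(u),
\end{displaymath}
where $\sigma$ is the invariant probability measure on the sphere \cite{schneider_book}. It is continuous in the Hausdorff metric.

The problem of characterizing the Steiner point by additivity and equivariance was raised by Gr\"unbaum \cite{gruenbaum} in 1963. Shephard \cite{shephard}, for $n=2$, and Schneider \cite{schneider71}, for all $n$, proved that $\st$ is the only continuous additive map which commutes with proper motions. Meyer \cite{meyer} gave a version for uniformly continuous maps, and Positsel'skii \cite{positselskii} showed that continuity is needed only at the ball. By an example of Sallee \cite{sallee}, it cannot simply be omitted.

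It remains to decide whether continuity may be replaced by the requirement that the point lies in the body. For maps defined on polytopes, questions of this kind were studied by Berg \cite{berg}. They are tied to characterizations of spherical volume such as the one in \cite{schneider78}; see \cite{knoerr} for recent work on invariant valuations on polytopes. Without continuity, however, there is no approximation argument leading from polytopes to convex bodies. Additive selections may indeed be discontinuous, as the lexicographic maximum shows \cite{zivaljevic}. To our knowledge, the question for convex bodies has not been decided in any dimension $n \geq 2$. Our first theorem answers it.

\begin{MainTheorem} \label{mainthm_selection}
Let $n \geq 2$. The Steiner point is the only equivariant additive selection on $\K^n$.
\end{MainTheorem}

If $s$ is a selection, then $s(K)-\st(K)$ belongs to the difference body $K-K$. For $n \geq 3$, Theorem \ref{mainthm_selection} is therefore contained in the following statement.

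\begin{MainTheorem} \label{mainthm_width}
Let $n \geq 3$ and let $t:\K^n \to \R^n$ be additive and equivariant. If $t(K) \in K-K$ for all $K$, then $t=0$.
\end{MainTheorem}

Vitale \cite{vitale} proved that the Steiner point has no continuous extension to the compact convex subsets of an infinite-dimensional Hilbert space. Such an extension would be an equivariant additive selection. Our last theorem shows that continuity is not the obstacle.

\begin{MainTheorem} \label{mainthm_hilbert}
On the non-empty compact convex subsets of an infinite-dimensional real Hilbert space there is no additive selection which commutes with all orthogonal transformations.
\end{MainTheorem}

{\bf Remarks:}
\begin{enumerate}
\item In Theorem \ref{mainthm_width} it is not enough to bound $|t(K)|$ by the diameter of $K$. Let $S_1^s(K,\cdot)$ be the singular part of the first area measure and put $t(K):=\int u \, dS_1^s(K,u)$. This map is additive, equivariant and bounded by a multiple of the diameter. It vanishes on polytopes and on bodies with smooth support function, because the first area measure has its centroid at the origin. It does not vanish on a two-dimensional half-disc.
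\item Theorem \ref{mainthm_width} is false for $n=2$. The sum of the edge vectors of the positively oriented boundary of $K$ is additive, equivariant and lies in $K-K$. The planar case of Theorem \ref{mainthm_selection} thus needs a separate argument.
\item The proof of Theorem \ref{mainthm_width} treats $t$ as a linear functional on functions whose Hessian is a measure. The spectral gap behind the solution of the Ruziewicz problem \cite{drinfeld, margulis, sullivan} shows that $t$ is controlled by the singular part of the Hessian. This part has rank one \cite{alberti}, and on functions with nearly rank one Hessian the condition $t(K) \in K-K$ gains an arbitrarily small factor.
\end{enumerate}

\subsection*{Plan of the paper}
Section \ref{sec_prels} fixes notation and states the results we use. In Section \ref{sec_local} we obtain the small factor just mentioned. In Section \ref{sec_spreading} we use finitely many rotations to extend this estimate to infinite sums of functions with small supports. Theorem \ref{mainthm_width} is proved in Section \ref{sec_singular}. Sections \ref{sec_plane} and \ref{sec_hilbert}, which rely only on Subsection \ref{subsec_linear}, treat the plane and Hilbert space.

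\section{Preliminaries}
\label{sec_prels}

We write $k:=n-1$ and $\R^n=\R^k \times \R$, and put $v:=(0,1)$. The open Euclidean ball of radius $r$ about the origin of $\R^k$ is $B_r$, and $|E|$ is the Lebesgue measure of $E \subset \R^k$. The letters $c,C$ stand for positive constants which depend only on $n$.

\subsection{Additive maps as linear functionals}
\label{subsec_linear}

Let $\mathcal D$ be the vector space of differences of support functions, with the action $(\gamma H)(X):=H(\gamma^{-1}X)$. Let $t$ be an additive map which is bounded on the convex bodies in the unit ball. The function $a \mapsto t(aK)$ is additive and locally bounded on $[0,\infty)$, hence linear. Therefore
\begin{displaymath}
 t(h_K-h_L):=t(K)-t(L)
\end{displaymath}
is a well-defined $\R$-linear map on $\mathcal D$. It is equivariant if $t$ is. The condition $t(K) \in K-K$ means that
\begin{equation} \label{eq_width}
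 |\langle t(h_K),u\rangle| \leq h_K(u)+h_K(-u), \quad u \in S^{n-1}.
\end{equation}

A continuous, positively $1$-homogeneous function on $\R^n$, $n \geq 2$, which is convex near every point $X \neq 0$ is a support function. Indeed, it is convex on every line missing the origin, and by continuity on every line.

\subsection{Semiconvex functions}

We write $D^2f$ for the distributional Hessian, and understand inequalities between matrices in the sense of quadratic forms. Let $\mathcal S$ be the cone of continuous, compactly supported functions $f$ on $\R^k$ such that $D^2f \geq -\Lambda I$ for some $\Lambda$. Equivalently, $f+\frac{\Lambda}{2}|x|^2$ is convex. Such an $f$ is Lipschitz and $D^2f$ is a measure. By Alexandrov's theorem, $f$ is twice differentiable almost everywhere, and its pointwise Hessian is the density of the absolutely continuous part of $D^2f$ \cite[Chapter 6]{evans_gariepy}. The singular part $(D^2f)^s$ is positive semidefinite. If $\psi \geq 0$ is smooth, then $\psi f \in \mathcal S$ and $(D^2(\psi f))^s=\psi (D^2f)^s$.

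Alberti's theorem, applied to $\nabla f$, gives the following.

\begin{Proposition}[\cite{alberti}] \label{prop_alberti}
Let $f \in \mathcal S$ and $\mu:=(\Delta f)^s$. There is a Borel map $\xi:\R^k \to S^{k-1}$ such that $(D^2f)^s=\xi\xi^T\mu$.
\end{Proposition}

For $f \in \mathcal S$, set $\tilde f(x,y):=yf(x/y)$ if $y>0$ and $\tilde f(x,y):=0$ otherwise. A positively $1$-homogeneous function is convex on $\{y>0\}$ if and only if it is convex on $\{y=1\}$. Hence $\tilde f+M|\cdot|$ is a support function for large $M$, and $\tilde f \in \mathcal D$. We abbreviate $t(f):=t(\tilde f)$.

For $0<\theta<1$ and $\xi \in S^{k-1}$, we put
\begin{displaymath}
 A=A_{\theta,\xi}:=\xi\xi^T+\theta^2(I-\xi\xi^T), \quad \|x\|_A^2:=x^TAx, \quad \Delta_Af:=\tr(A^{-1}D^2f).
\end{displaymath}
Then $\theta|x| \leq \|x\|_A \leq |x|$. An {\it $A$-ball} is an open ball for this norm, and $aQ$ is the ball concentric with $Q$ with $a$ times its radius. The phrase {\it $r$ is small} means that $r \leq r_0(n,\theta)$, where $r_0$ will be decreased finitely many times. The constants $c,C$ never depend on $\theta$, $\xi$ or $r$.

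Let $U_r:=\{\gamma \in \SO(n): \|\gamma-I\|<r\}$, where the norm is the operator norm. This set is closed under inversion. For small $r$, $\gamma \in U_r$ and $x \in B_2$, define $\gamma x \in \R^k$ and $w_\gamma(x)>0$ by $\gamma(x,1)=w_\gamma(x)(\gamma x,1)$. The derivative of $x \mapsto \gamma x$ differs from $I$ by at most $Cr$. Thus, for small $r$,
\begin{equation} \label{eq_near_isometry}
\begin{gathered}
 \gamma B_1 \subset B_2, \quad \gamma B_r \subset B_{3r}, \quad w_\gamma \leq 2,\\
 \|\gamma x-\gamma x'\|_A \leq 2\|x-x'\|_A, \quad x,x' \in B_2.
\end{gathered}
\end{equation}
If $f \in \mathcal S$ is supported in $B_1$, then $\gamma \tilde f$ corresponds to the function $\gamma f:=w \cdot (f \circ \psi)$, where $w=w_{\gamma^{-1}}$ and $\psi(x)=\gamma^{-1}x$. Differentiating $\tilde f$ twice gives $D^2(\gamma f)=w\, D\psi^T (D^2f \circ \psi) D\psi$ in the sense of distributions. Consequently, for an open set $Q \subset B_1$,
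\begin{equation} \label{eq_rotated_hessian}
 \spt f \subset Q, \quad D^2f \geq -A \quad \Longrightarrow \quad D^2(\gamma f) \geq -8\cdot 1_{\gamma Q}\,A.
\end{equation}

We will also use Whitney coverings \cite[Chapter VI]{stein}. For a bounded open set $O \subset \R^k$, there are open balls $Q_i$ of radii $\rho_i$ with $2Q_i \subset O$ and $\dist(Q_i,\R^k \setminus O) \leq C\rho_i$, such that no point lies in more than $N_0=N_0(k)$ of them. Moreover, there are non-negative $\chi_i \in C_c^\infty(Q_i)$ with $\sum_i \chi_i=1_O$ and $\|D^j\chi_i\| \leq C\rho_i^{-j}$ for $j=1,2$. By a linear change of variables, this holds for the norm $\|\cdot\|_A$ with the same constants.

\subsection{Spectral gap}

The next result is due to Margulis \cite{margulis} and Sullivan \cite{sullivan} for $n \geq 5$ and to Drinfeld \cite{drinfeld} for $n=3,4$; see also \cite{lubotzky}.

\begin{Proposition} \label{prop_gap}
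Let $n \geq 3$. There is a finitely supported probability measure $\pi$ on $\SO(n)$ such that convolution with $\pi$ has norm less than $1$ on the functions of mean zero in $L^2(\SO(n))$.
\end{Proposition}

Every irreducible representation occurs in $L^2(\SO(n))$. Hence, for every continuous unitary representation $\rho$,
\begin{equation} \label{eq_gap}
 \int \rho(\gamma)\, d\pi^{*m}(\gamma) \longrightarrow \int \rho(\gamma)\, d\gamma \quad (m \to \infty)
\end{equation}
in operator norm, where $d\gamma$ is the Haar probability measure.

\section{An anisotropic local estimate}
\label{sec_local}

In Sections \ref{sec_local}--\ref{sec_singular}, we assume that $n \geq 3$ and that $t$ satisfies the hypotheses of Theorem \ref{mainthm_width}.

\begin{Lemma} \label{lemma_smooth}
If $H \in \mathcal D$ is smooth outside the origin, then $t(H)=0$.
\end{Lemma}

\proof
The function $H+C\|H\|_{C^2(S^{n-1})}|\cdot|$ is convex, so $|t(H)| \leq C\|H\|_{C^2(S^{n-1})}$ by \eqref{eq_width}. By density, we may assume that $H|_{S^{n-1}}$ is a spherical harmonic of some degree $m$. If $m \neq 1$, these harmonics form an irreducible representation which is not isomorphic to $\R^n$, and Schur's lemma applies. If $m=1$, then $H$ is the support function of a point, and \eqref{eq_width} applies.
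\endproof

\begin{Proposition} \label{prop_local}
Let $A=A_{\theta,\xi}$ and let $r$ be small. If $f \in \mathcal S$ is supported in $B_r$ and $D^2f \geq -A$, then
\begin{displaymath}
 |t(f)| \leq C\theta r^k.
\end{displaymath}
\end{Proposition}

\proof
\emph{Step 1.} Let $u \in S^{n-1}$ be a vector whose component $u'$ in $\R^k$ has length at least $\frac12$, and put $e:=u'/|u'|$. We claim that, for $r$ below a bound depending on $A$ and $u$,
\begin{equation} \label{eq_directional}
 |\langle t(f),u\rangle| \leq C \|e\|_A^2\, r^k.
\end{equation}

Let $\Pi$ be the orthogonal projection onto $u^\perp$ and $\delta:=2\|e\|_A^2$. With $M>0$ to be chosen, consider the support function
\begin{displaymath}
 H(X):=M|\Pi X|+\delta h_E(X), \quad E:=\{Y \in \R^n: |Y| \leq 1,\ |\langle Y-v,u\rangle| \leq 2r\}.
\end{displaymath}
It is invariant under the stabilizer of $u$, and $H(u)+H(-u) \leq 4\delta r$.

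For $x \in B_{2r}$, the unit vector in the direction of $(x,1)$ lies in $E$. Hence $H(x,1)$ agrees on $B_{2r}$ with
\begin{displaymath}
 \phi(x):=M|\Pi(x,1)|+\delta\sqrt{1+|x|^2},
\end{displaymath}
a function which does not depend on $r$. Since $|\Pi v|=|u'|>0$, it is smooth near $0$. We have $D^2\phi(0)=MP+\delta I$, where $P$ is positive semidefinite. The kernel of $P$ consists of the vectors of $\R^k$ in the span of $u$ and $v$, so it equals $\R e$. The form $\delta I-A$ is positive on $e$, and therefore $MP+\delta I-A$ is positive definite for large $M$. Fix such an $M$. If $r$ is small enough, then $D^2\phi \geq A$ on $B_{2r}$, and $H+\tilde f$ is convex.

The orbit of $v$ under the stabilizer of $u$ is a sphere of dimension $k-1$ and radius at least $\frac12$. Choose $N \geq cr^{1-k}$ rotations $\gamma_j$ fixing $u$ such that the points $\gamma_jv$ have mutual distances greater than $2r$. On the unit sphere, the supports of the $\gamma_j\tilde f$ are pairwise disjoint and do not contain $\pm u$. Thus $H':=H+\sum_j\gamma_j\tilde f$ is convex near every non-zero point. It is a support function with $H'(\pm u)=H(\pm u)$. By equivariance and \eqref{eq_width},
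\begin{displaymath}
 N|\langle t(f),u\rangle|=|\langle t(H')-t(H),u\rangle| \leq 8\delta r,
\end{displaymath}
which proves \eqref{eq_directional}.

\emph{Step 2.} Let $\xi,e_2,\ldots,e_k$ be an orthonormal basis of $\R^k$; recall that $k \geq 2$. We apply \eqref{eq_directional} to the vectors
\begin{displaymath}
 e_2,\ldots,e_k, \quad \frac{e_2+v}{\sqrt2}, \quad \frac{e_2+\theta\xi}{\sqrt{1+\theta^2}}.
\end{displaymath}
In each case $\|e\|_A^2 \leq 2\theta^2$. Different choices of $\xi$ give congruent configurations, so the bound on $r$ depends only on $n$ and $\theta$. It follows that the inner products of $t(f)$ with $e_2,\ldots,e_k$, $v$ and $\theta\xi$ are bounded by $C\theta^2r^k$, which gives the statement.
\endproof

\section{Spreading small sets by rotations}
\label{sec_spreading}

The aim of this section is to replace $r^k$ in Proposition \ref{prop_local} by the measure of a set outside of which $f$ vanishes. This set may be dense in $B_r$. Since $t$ is only finitely additive, only finitely many rotations may be used. Expansion is used in a similar spirit in \cite{grabowski} to construct measurable equidecompositions. In our situation the pieces are balls of unrelated sizes, and they cannot be cut.

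The first lemma is a weak form of the local spectral gap studied in \cite{boutonnet}.

\begin{Lemma} \label{lemma_expansion}
For $0<r<1$ and $\eta>0$ there is a non-empty finite set $S \subset U_r$ such that every Borel set $E \subset S^{n-1}$ with $\sigma(E) \geq \eta$ satisfies $\sigma(SE) \geq cr^k$.
\end{Lemma}

\proof
Let $\rho$ be the representation of $\SO(n)$ on $L^2(S^{n-1})$. For a continuous function $\phi$ on $\SO(n)$, put
\begin{displaymath}
 T_m:=\int \phi(\gamma)\rho(\gamma)\,d\pi^{*m}(\gamma), \quad T:=\int \phi(\gamma)\rho(\gamma)\,d\gamma.
\end{displaymath}
Then $\|T_m-T\| \to 0$. If $\phi$ is a matrix coefficient of a finite-dimensional unitary representation $\rho'$, this follows from \eqref{eq_gap} for $\rho' \otimes \rho$. The general case follows from the Peter--Weyl theorem, as both operators have norm at most $\|\phi\|_\infty$.

Take $\phi(\gamma):=\max(0,r-\|\gamma-I\|)$. The operator $T$ has a continuous kernel, whose value at $(Y,X)$ is the mean of $\phi$ over $\{\gamma:\gamma X=Y\}$. The kernel is positive if $|X-Y|<r$, so it is at least some $b>0$ if $|X-Y| \leq 2r/3$.

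Cover the sphere by $N$ caps of Euclidean radius $r/3$ and set $S:=(\spt \pi^{*m} \cap U_r) \cup \{I\}$. If $\sigma(E) \geq \eta$, then one of the caps, say $D$, satisfies $\sigma(E \cap D) \geq \eta/N$. For $F:=D \setminus SE$ we have $\langle T_m1_{E \cap D},1_F\rangle=0$, and hence
\begin{displaymath}
 \frac{b\eta}{N}\,\sigma(F) \leq \langle T1_{E \cap D},1_F\rangle \leq \|T_m-T\|.
\end{displaymath}
For large $m$, independent of $E$, this gives $\sigma(F) \leq \sigma(D)/2$. Thus $\sigma(SE) \geq \sigma(D)/2 \geq cr^k$.
\endproof

\begin{Definition}
A finite or countable family of $A$-balls in $B_r$ is called admissible if no point lies in more than $N_0$ of them.
\end{Definition}

\begin{Lemma} \label{lemma_packing}
Let $r$ be small, let $(Q_i)$ be a non-empty admissible family, and put $\epsilon:=r^{-k}\sum_i|Q_i|$. There are a finite set $S \subset U_r$ and numbers $p(i,\gamma) \geq 0$, $\gamma \in S$, such that $\sum_{\gamma \in S}p(i,\gamma)=1$ for every $i$ and
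\begin{equation} \label{eq_load}
 \sum_{i}\sum_{\gamma \in S} p(i,\gamma)1_{\gamma Q_i}(x) \leq C\epsilon, \quad x \in \R^k.
\end{equation}
\end{Lemma}

\proof
\emph{Step 1.} Take $S$ from Lemma \ref{lemma_expansion} with $\eta:=\epsilon r^k$. By compactness of a product of simplices, it suffices to find the weights for each finite subfamily, with the same $S$ and $\epsilon$. For a finite family, \eqref{eq_load} consists of finitely many linear inequalities. By the minimax theorem, it is enough to show that every finitely supported probability measure $\nu$ on $\R^k$ satisfies
\begin{equation} \label{eq_dual}
 \sum_i m_i \leq C\epsilon, \quad \text{where } m_i:=\min_{\gamma \in S}\nu(\gamma Q_i).
\end{equation}

\emph{Step 2.} For an $A$-ball $P$, let $m(P):=\sum_{Q_i \subset P}m_i$. By admissibility,
\begin{equation} \label{eq_mass}
 m(P) \leq N_0\,\nu(\gamma(P \cap B_r)) \leq N_0, \quad \gamma \in S.
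\end{equation}
Let $L \geq N_0$ be a constant, to be chosen in terms of $n$. Call $P$ {\it heavy} if $m(P)>Lr^{-k}|P|$. The balls $Q_i$ which are not heavy contribute at most $L\epsilon$ to \eqref{eq_dual}.

A heavy ball meets $B_r$ and has volume at most $r^k$. Its Euclidean diameter is then at most $Cr/\theta$, so it lies in $B_1$ if $r$ is small. For each heavy $Q_i$, let $P_i$ be the largest heavy ball among the $2^jQ_i$, $j \geq 0$. By Vitali's covering lemma, there is a set $J$ of indices such that the $P_a$, $a \in J$, are disjoint and each $P_i$ lies in some $3P_a$. Put $E:=\bigcup_{a \in J}P_a$. Since $4P_a$ is not heavy,
\begin{equation} \label{eq_heavy}
 \sum_{Q_i \text{ heavy}}m_i \leq \sum_{a \in J}m(4P_a) \leq 4^kLr^{-k}|E|.
\end{equation}

\emph{Step 3.} Let $a \in J$ and $\gamma \in S$. By \eqref{eq_near_isometry}, the set $\gamma P_a$ lies in an $A$-ball $P'$ with $|P'|=2^k|P_a|$. By \eqref{eq_mass},
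\begin{displaymath}
 |P'| \leq 2^kN_0L^{-1}r^k\,\nu(P').
\end{displaymath}
Vitali's lemma, applied to these balls, yields $|SE| \leq 6^kN_0L^{-1}r^k$.

Identify $\R^k$ with a hemisphere by radial projection. On $B_2$, the measure $\sigma$ is comparable to Lebesgue measure. We may therefore fix $L=L(n)$ so large that $\sigma(SE)<cr^k$, with $c$ from Lemma \ref{lemma_expansion}. That lemma gives $\sigma(E)<\eta$, and so $|E| \leq C\epsilon r^k$. Together with \eqref{eq_heavy}, this proves \eqref{eq_dual}.
\endproof

\begin{Proposition} \label{prop_sums}
Let $r$ be small and let $(Q_i)$ be admissible. Let $f_i \in \mathcal S$ satisfy $\spt f_i \subset Q_i$ and $D^2f_i \geq -A$. Then $f:=\sum_if_i$ belongs to $\mathcal S$ and
\begin{displaymath}
 |t(f)| \leq C\theta\sum_i|Q_i|.
\end{displaymath}
\end{Proposition}

\proof
Let $x_i$ and $\rho_i$ be the center and the radius of $Q_i$. The convex function $f_i+\frac12\|\cdot-x_i\|_A^2$ equals $\frac12\|\cdot-x_i\|_A^2$ near $\partial Q_i$. Comparing it with its boundary values and with a tangent plane at a boundary point, we get $|f_i| \leq 2\rho_i^2$. If the family is infinite, then $\rho_i \to 0$ by admissibility. Hence, for every sequence $a=(a_i)$ in $[0,1]$, the sum $f_a:=\sum_ia_if_i$ converges uniformly, and $D^2f_a \geq -N_0A$. By Proposition \ref{prop_local},
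\begin{displaymath}
 \tau:=\sup_a|t(f_a)|<\infty.
\end{displaymath}

Take $S$, $p$ and $\epsilon$ from Lemma \ref{lemma_packing}. Given $a$, put
\begin{displaymath}
 g_\gamma:=\sum_ia_i\,p(i,\gamma)f_i, \quad W:=\sum_{\gamma \in S}\gamma g_\gamma.
\end{displaymath}
Then $\sum_\gamma g_\gamma=f_a$. The function $W$ is supported in $B_{4r}$, and $D^2W \geq -C\epsilon A$ by \eqref{eq_rotated_hessian} and \eqref{eq_load}. Proposition \ref{prop_local} gives
\begin{displaymath}
 |t(W)| \leq C\theta\epsilon r^k=C\theta\sum_i|Q_i|.
\end{displaymath}

On the other hand, $t(W)-t(f_a)=\sum_\gamma(\gamma-I)t(g_\gamma)$. The sum of the $g_\gamma$ over any subset of $S$ is again of the form $f_{a'}$. Splitting $S$ according to the sign of each coordinate of $t(g_\gamma)$, we obtain $\sum_\gamma|t(g_\gamma)| \leq 2n\tau$. Therefore
\begin{displaymath}
 \tau \leq C\theta\sum_i|Q_i|+2nr\tau,
\end{displaymath}
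and the statement follows if $r \leq 1/(4n)$.
\endproof

\section{Reduction to the singular part of the Hessian}
\label{sec_singular}

We now split a semiconvex function into a $C^{1,1}$ function and a sum of the type just considered. This is a Calder\'on--Zygmund decomposition, in which the regular part is an envelope of paraboloids as in \cite{lasry_lions}. Throughout, $A=A_{\theta,\xi}$ and $r$ is small.

\begin{Lemma} \label{lemma_envelope}
Let $f \in \mathcal S$ satisfy $D^2f \geq -\Lambda A$ with $\Lambda \geq 0$, and let $\lambda>0$. Suppose that the closed Euclidean neighborhood of $\spt f$ of radius $\theta^{-1}(2\|f\|_\infty/\lambda)^{1/2}$ lies in $B_r$. Then there is a $C^{1,1}$ function $g \geq f$, supported in $B_r$, such that the following holds with $O:=\{f<g\}$.
\begin{enumerate}
\item $-\Lambda A \leq D^2g \leq \lambda A$.
\item If $f(x+y) \leq f(x)+\langle b,y\rangle+\frac\lambda2\|y\|_A^2$ for some $b$ and all $y$, then $x \notin O$.
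\item $\Delta_Ag \geq \lambda-k\Lambda$ almost everywhere on $O$.
\item $|t(f)-t(g)| \leq C\theta(\Lambda+\lambda)|O|$.
\end{enumerate}
\end{Lemma}

\proof
Define
\begin{displaymath}
 g(x):=\sup_p\int\Big(f(x+y)-\frac\lambda2\|y\|_A^2\Big)\,dp(y),
\end{displaymath}
where $p$ runs over the finitely supported probability measures with mean $0$. Then $f \leq g \leq \|f\|_\infty$, and (2) is immediate. Outside the given neighborhood of $\spt f$, condition (2) holds with $b=0$. Hence $g$ is supported in $B_r$ and $O \subset B_r$.

The function $g+\frac\Lambda2\|\cdot\|_A^2$ is a supremum of convex functions. The function $G:=g-\frac\lambda2\|\cdot\|_A^2$ is the concave envelope of $F:=f-\frac\lambda2\|\cdot\|_A^2$. This proves (1), and in particular $g \in C^{1,1}$.

Let $x \in O$ and let $\ell \geq G$ be affine with $\ell(x)=G(x)$. Since $\ell-F$ grows quadratically, $N:=\{\ell=F\}$ is compact. If $x \notin \conv N$, there is an affine function $\ell'$ which is positive on $N$ and negative at $x$. Then $\ell+\delta\ell' \geq F$ for small $\delta>0$, contradicting $\ell(x)=G(x)$. Thus $x \in \conv N \setminus N$, and $x$ is an interior point of a segment on which $G=\ell$. If $g$ is twice differentiable at $x$, it follows that one eigenvalue of $A^{-1}D^2g(x)$ equals $\lambda$. The others are at least $-\Lambda$, which proves (3).

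For (4), put $Z:=f-g \leq 0$ and $M:=\Lambda+\lambda$, so that $D^2Z \geq -MA$. If $z \notin O$, the convex function $Z+\frac M2\|\cdot-z\|_A^2$ vanishes at $z$ and is at most $\frac M2\|\cdot-z\|_A^2$. Its only subgradient at $z$ is therefore $0$, and it is non-negative. Hence
\begin{displaymath}
 |Z(x)| \leq \frac M2\inf_{z \notin O}\|x-z\|_A^2.
\end{displaymath}
Take a Whitney covering $(Q_i,\chi_i)$ of $O$ for the norm $\|\cdot\|_A$. On $2Q_i$ we have $|Z| \leq CM\rho_i^2$. By the interior Lipschitz estimate for convex functions, $Z$ is $CM\rho_i$-Lipschitz on $Q_i$ for this norm. The product rule gives $D^2(\chi_iZ) \geq -CMA$. Since $Z=\sum_i\chi_iZ$ and $\sum_i|Q_i| \leq N_0|O|$, Proposition \ref{prop_sums} yields (4).
\endproof

\begin{Lemma} \label{lemma_c11}
If $f \in C^{1,1}(\R^k)$ is supported in $B_r$, then $t(f)=0$.
\end{Lemma}

\proof
Let $f_j$ be the difference between $f$ and its mollification at scale $1/j$. By Lemma \ref{lemma_smooth}, $t(f_j)=t(f)$. We have $D^2f_j \geq -\Lambda A$ with $\Lambda$ independent of $j$. Moreover, $f_j \to 0$ uniformly and $D^2f_j \to 0$ in $L^{2k}$.

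Fix $\lambda>0$. For large $j$, Lemma \ref{lemma_envelope} applies to $f_j$ and gives $g_j$ and $O_j$. Let $m_j$ be the Hardy--Littlewood maximal function of $\|D^2f_j\|^{2k}$. By Morrey's inequality,
\begin{displaymath}
 |\nabla f_j(x+y)-\nabla f_j(x)| \leq C\,m_j(x)^{1/(2k)}|y|.
\end{displaymath}
By (2), the set $O_j$ is contained in $\{Cm_j^{1/(2k)}>\lambda\theta^2\}$. The weak type estimate for the maximal function shows that $|O_j| \to 0$.

By (1) and Proposition \ref{prop_local} applied to $-g_j$, we have $|t(g_j)| \leq C\lambda\theta r^k$. Using (4) and letting $j \to \infty$, we obtain $|t(f)| \leq C\lambda\theta r^k$. Now let $\lambda \to 0$.
\endproof

\begin{Proposition} \label{prop_singular}
If $f \in \mathcal S$ is supported in $B_r$, then
\begin{displaymath}
 |t(f)| \leq C\theta\,(\Delta_Af)^s(\R^k).
\end{displaymath}
\end{Proposition}

\proof
Choose $\Lambda \geq 0$ with $D^2f \geq -\Lambda A$. For large $\lambda$, Lemma \ref{lemma_envelope} gives $g_\lambda$ and $O_\lambda$. Since $t(g_\lambda)=0$ by Lemma \ref{lemma_c11},
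\begin{equation} \label{eq_noncontact}
 |t(f)| \leq C\theta(\Lambda+\lambda)|O_\lambda|.
\end{equation}

Let $\omega \in L^1(\R^k)$ be the density of the absolutely continuous part of $\Delta_Af$. The measure $\Delta_A(f-g_\lambda)$ has total integral zero. The function $f-g_\lambda$ attains its maximum at every point outside $O_\lambda$, so $\omega-\Delta_Ag_\lambda \leq 0$ almost everywhere there. Together with (3), this gives
\begin{displaymath}
 (\lambda-k\Lambda)|O_\lambda| \leq \int_{O_\lambda}\Delta_Ag_\lambda \leq (\Delta_Af)^s(\R^k)+\int_{O_\lambda}|\omega|.
\end{displaymath}
As $\lambda \to \infty$, we first get $|O_\lambda| \to 0$, and then $\limsup \lambda|O_\lambda| \leq (\Delta_Af)^s(\R^k)$. The statement follows from \eqref{eq_noncontact}.
\endproof

The operator $\Delta_A$ has coefficients of size $\theta^{-2}$. The rank one theorem allows us to replace it by the ordinary Laplacian.

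\begin{Corollary} \label{cor_singular}
If $f \in \mathcal S$ is supported in $B_r$, then $|t(f)| \leq C\theta\,(\Delta f)^s(\R^k)$.
\end{Corollary}

\proof
Write $(D^2f)^s=\xi\xi^T\mu$ as in Proposition \ref{prop_alberti}. By inner regularity, there are finitely many unit vectors $\xi_a$ and disjoint compact sets $E_a$ such that $|\xi-\xi_a| \leq \theta$ on $E_a$ and
\begin{displaymath}
 \mu\Big(\R^k \setminus \bigcup_aE_a\Big) \leq \theta^2\mu(\R^k).
\end{displaymath}
Choose smooth functions $\psi_a \geq 0$ with $\sum_a\psi_a=1$ and $\psi_a=1$ on $E_a$. Put $A_a:=A_{\theta,\xi_a}$. The function $\xi^TA_a^{-1}\xi$ is at most $2$ on $E_a$ and at most $\theta^{-2}$ everywhere. Applying Proposition \ref{prop_singular} to each $\psi_af$ with the matrix $A_a$, we find
\begin{displaymath}
 |t(f)| \leq C\theta\sum_a\int\psi_a\,\xi^TA_a^{-1}\xi\,d\mu \leq 3C\theta\,\mu(\R^k).
\end{displaymath}
\endproof

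\proof[Proof of Theorem \ref{mainthm_width}]
Let $K \in \K^n$ and $0<\theta<1$, and let $r$ be small. Choose a maximal $r/4$-separated set $\{v_j\}$ in $S^{n-1}$ and a smooth partition of unity $(\chi_j)$ subordinate to the caps of radius $r/2$ about the $v_j$. Extend the $\chi_j$ to $0$-homogeneous functions, and take rotations $\gamma_j$ with $\gamma_jv_j=v$. Then $\gamma_j(\chi_jh_K)=\tilde f_j$, where $f_j \in \mathcal S$ is supported in $B_r$. With the convex function $h_j:=h_{\gamma_jK}(\cdot,1)$, we have $(\Delta f_j)^s(\R^k) \leq (\Delta h_j)(B_r)$.

Let $\Omega:=\{(yx,y):x \in B_r,\ 1<y<2\}$. The Laplacian of $h_{\gamma_jK}$ on $\R^n$ dominates its Laplacian in the first $k$ variables. By homogeneity,
\begin{displaymath}
 (\Delta h_K)(\gamma_j^{-1}\Omega) \geq \int_1^2y^{k-1}dy \cdot (\Delta h_j)(B_r) \geq (\Delta h_j)(B_r).
\end{displaymath}
The sets $\gamma_j^{-1}\Omega$ lie in $\{|X|<3\}$, and no point lies in more than $C$ of them. Corollary \ref{cor_singular} now gives
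\begin{displaymath}
 |t(K)| \leq \sum_j|t(f_j)| \leq C\theta\,(\Delta h_K)(\{|X|<3\}).
\end{displaymath}
Since $\theta$ is arbitrary, $t(K)=0$.
\endproof

\section{The planar case}
\label{sec_plane}

We identify $\R^2$ with $\mathbb C$. For $K \in \K^2$, let $\mu_K$ be the image of arc length under the unit tangent map of the positively oriented boundary, where a segment is traversed twice. This is the area measure of $K$, rotated by a right angle. The map $K \mapsto \mu_K$ is additive and equivariant. It identifies translation classes of convex bodies with positive measures on the unit circle satisfying $\int z\,d\mu=0$, and weak convergence of the measures implies convergence of the bodies up to translations \cite[Chapter 8]{schneider_book}.

\proof[Proof of Theorem \ref{mainthm_selection}]
Let $s$ be an equivariant additive selection and $t:=s-\st$. For $n \geq 3$ we have $t=0$ by Theorem \ref{mainthm_width}, so let $n=2$.

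The map $t$ is translation invariant and $|t(K)| \leq \|\mu_K\|$. If a signed measure $\mu$ satisfies $\int z\,d\mu=0$, then adding the same point mass, of size at most $\|\mu\|$, to $\mu_+$ and $\mu_-$ turns both into measures of convex bodies. Hence $t$ defines a bounded linear map on such measures. We extend it to all signed measures by letting it vanish on the densities $\cos\alpha$ and $\sin\alpha$, where $z=e^{i\alpha}$. The extension is bounded and equivariant. For $m=0$ and $m \geq 2$, the densities $\cos m\alpha$ and $\sin m\alpha$ are invariant under a non-trivial rotation, so $t$ vanishes on them. It follows that $t$ vanishes on all absolutely continuous measures.

Suppose that $t(\mu) \neq 0$ for some positive measure $\mu$. There is a non-zero function $b \in L^\infty(\mu;\mathbb C)$ with
\begin{displaymath}
 t(\phi\mu)=\int\phi(z)b(z)z\,d\mu(z), \quad \phi \in L^1(\mu).
\end{displaymath}
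Let $b_0 \neq 0$ be in the essential range of $b$. Restrict $\mu$ to a set of positive measure which lies in an arc of length $1/j$ and on which $|b-b_0|<1/j$. After normalizing and rotating, we obtain probability measures $\nu_j$ which converge weakly to the point mass at $1$ and satisfy $t(\nu_j) \to b_0$.

Let $T$ be a triangle and $a$ one of its positively oriented edge vectors. In $\mu_T$, replace the atom belonging to $a$ by $|a|$ times the rotation of $\nu_j$ by $a/|a|$. Replace the other two atoms by uniform measures on arcs of length $1/j$ around them, with masses chosen so that the barycenter is $0$. These masses converge to the corresponding edge lengths. For large $j$ we obtain convex bodies $K_j$ with $K_j \to T$ and $t(K_j) \to b_0a$. Since $\st(K_j)+t(K_j) \in K_j$ and $\st$ is continuous,
\begin{equation} \label{eq_triangle}
 \st(T)+b_0a \in T.
\end{equation}

Let $T$ have the vertices $-1,1,i\epsilon$. Its edge vectors are $2$ and $-1\pm i\epsilon$, and $\st(T)=i\epsilon\arctan(\epsilon)/\pi$. Taking $a=2$ in \eqref{eq_triangle} and letting $\epsilon \to 0$, we see that $b_0$ is real. For the other two edges, the imaginary part of \eqref{eq_triangle} gives $|b_0| \leq \arctan(\epsilon)/\pi$. Thus $b_0=0$, a contradiction.
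\endproof

\section{Selections in Hilbert space}
\label{sec_hilbert}

We show that a selection would produce an almost invariant finitely additive measure on a free group. The passage from functions on the unit sphere to quadratic forms is familiar from the theory of amenable representations \cite{bekka}. Free groups were also used by Hamad \cite{hamad} to exclude equivariant projections from Lipschitz functions onto linear functionals. In our case the convex sets have to be compact, which forces us to use weights that are only almost invariant.

\proof[Proof of Theorem \ref{mainthm_hilbert}]
Suppose that $s$ is such a selection. As in Subsection \ref{subsec_linear}, we extend it linearly to differences of support functions. Let $\Gamma$ be the free group on $\alpha,\beta$, with identity $1$ and word length $|g|$. Passing to a closed subspace, we may assume that the Hilbert space has an orthonormal basis $(e_i)$ indexed by $J:=\{0\} \sqcup \Gamma$. For $0<\epsilon<\frac12$, define a compact operator by
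\begin{displaymath}
 Te_0:=e_0, \quad Te_g:=(1+\epsilon)^{-|g|}e_g.
\end{displaymath}
In this proof, $C$ denotes absolute constants.

\emph{Step 1.} Let $\Phi$ be positively $1$-homogeneous and smooth outside $0$, and suppose that $\|\Phi\|:=\sup_{|z|=1}(|\Phi(z)|+\|D^2\Phi(z)\|)$ is finite. Then $\Phi+\|\Phi\|\,|\cdot|$ is the support function of a closed convex set in the ball of radius $2\|\Phi\|$. The operator $T$ maps closed bounded convex sets to compact convex sets. Hence $s(\Phi \circ T)$ is defined, and
\begin{equation} \label{eq_hilbert_bound}
 |s(\Phi \circ T)| \leq 3\|\Phi\|.
\end{equation}
For $b \in \ell^\infty(J)$, put
\begin{displaymath}
 \Phi_b(z):=\frac{z_0}{|z|^2}\sum_{i \in J}b_iz_i^2, \quad m(b):=\langle s(\Phi_b \circ T),e_0\rangle.
\end{displaymath}
The derivatives of $\Phi_b$ up to order three are bounded by $C\|b\|_\infty$ on $\{\frac12 \leq |z| \leq 2\}$. Thus $m$ is a bounded, finitely additive signed measure on $J$. For $b \equiv 1$, the function $\Phi_b \circ T$ is the support function of $\{e_0\}$, so $m(J)=1$.

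\emph{Step 2.} Let $a \in \{\alpha,\beta\}$, and let $U$ be the orthogonal map with $Ue_0=e_0$ and $Ue_g=e_{ag}$. Then $TU=URT$ for a diagonal operator $R$ with $\|R-I\| \leq \epsilon$. Moreover, $\Phi_b \circ U=\Phi_{b'}$, where $b'_0=b_0$ and $b'_g=b_{ag}$. By equivariance,
\begin{displaymath}
 m(b)=\langle s(\Phi_b \circ TU),e_0\rangle=\langle s(\Phi_{b'} \circ RT),e_0\rangle.
\end{displaymath}
Since $\|\Phi_{b'} \circ R-\Phi_{b'}\| \leq C\epsilon\|b\|_\infty$, we obtain $|m(b)-m(b')| \leq C\epsilon\|b\|_\infty$ from \eqref{eq_hilbert_bound}. Consequently the variation $\mu:=|m|$ satisfies $|\mu(aW)-\mu(W)| \leq C\epsilon$ for all $W \subset \Gamma$.

Let $W(x)$ be the set of reduced words beginning with the letter $x$. From $\Gamma=W(a) \cup aW(a^{-1})$ we get
\begin{displaymath}
 \mu(W(a))+\mu(W(a^{-1})) \geq \mu(\Gamma)-C\epsilon.
\end{displaymath}
The four sets $W(\alpha^{\pm1}),W(\beta^{\pm1})$ are disjoint. Adding the inequalities for $\alpha$ and $\beta$ therefore gives $\mu(\Gamma) \leq 2C\epsilon$.

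\emph{Step 3.} It remains to bound $m(\{0\})$. The operator $T$ is the identity on the plane $P$ spanned by $e_0$ and $e_1$. For $w \in P \setminus \{0\}$, put $\Psi_w(z):=\langle w,z\rangle^3/|z|^2$. The reflection in the line $\R w$ and the rotations of $P$ commute with $T$. By equivariance, $s(\Psi_w \circ T)=\kappa|w|^2w$ with $\kappa$ independent of $w$. Set $w=e_0+\tau e_1$, take the $e_0$-component, and compare the coefficients of $\tau^0$ and $\tau^2$. This gives $m(\{0\})=\kappa=3m(\{1\})$. Hence
\begin{displaymath}
 1=m(\{0\})+m(\Gamma) \leq 4\mu(\Gamma) \leq 8C\epsilon,
\end{displaymath}
which is false for small $\epsilon$.
\endproof

\end{document}
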